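# The Bohnenblust–Hille constants grow subpolynomially

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the optimal Bohnenblust–Hille constants are $d^{o(1)}$ for real and complex $d$-linear forms, for complex polynomials of degree $d$, and for $d$-homogeneous functions on the Boolean cube. In each case the best previous bound was a positive power of $d$. For arbitrary degree-$d$ functions on the cube we obtain the constant $d^{1/2+o(1)}$, and $d^{o(1)}$ after an arbitrarily small loss in the exponent.

## 1. Results

Let $p_d=2d/(d+1)$. The Bohnenblust–Hille inequality bounds the $\ell_{p_d}$ norm of the coefficients of a degree-$d$ polynomial by a constant times its supremum norm, uniformly in the number of variables. Denote the optimal constants by

- $B_d^{\mathbb R}$ and $B_d^{\mathbb C}$ for $d$-linear forms on $\ell_\infty^n$;
- $D_d$ for polynomials on the polydisc;
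- $\mathrm{BH}^{=d}$ and $\mathrm{BH}^{\le d}$ for homogeneous and general real functions on $\{\pm1\}^n$.

Defant, Mastyło and Pérez [1] proved $\mathrm{BH}^{\le d}\le C^{\sqrt{d\log d}}$ and raised the question of polynomial growth. The best previous bounds known to me are these.

- Bayart, Pellegrino and Seoane-Sepúlveda [2] proved $B_d^{\mathbb R}=O(d^{0.365})$ and $B_d^{\mathbb C}=O(d^{0.212})$.
- Pellegrino and Teixeira proved that $D_d$ grows at most polynomially [3], and report the bound $d^{1/2+o(1)}$ in [4].
- Ivanisvili [5] proved polynomial growth on the cube. Slote, Tseng and Volberg [6] obtained $O(d^{2.943})$. Barbosa, Núñez-Alarcón, Pellegrino and Raposo [7] obtained $O(d^{5/2}\log^3d)$.

Throughout, $C$ denotes absolute constants, $d\ge3$, and
$$\ell=\frac{\log d}{\sqrt{\log\log d}},\qquad\text{so that } e^{C\ell}=d^{o(1)}.$$

**Theorem 1.** Each of $B_d^{\mathbb R}$, $B_d^{\mathbb C}$, $D_d$ and $\mathrm{BH}^{=d}$ is at most $e^{C\ell}$.

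**Theorem 2.** Let $f:\{\pm1\}^n\to[-1,1]$ have degree at most $d$.

(a) For every $K\ge1$, the sum of $\hat f(S)^2$ outside the $K^d$ largest coefficients is at most $e^{C\ell}(1+\log K)^2/K$.

(b) For $0<\varepsilon\le1$, $\ \|\hat f\|_{2d/(d+1-\varepsilon)}\le e^{C\ell}\varepsilon^{-2}$.

(c) $\|\hat f\|_{p_d}\le e^{C\ell}\min\{\sqrt d,\log(en)\}$.

(d) $\sum_S\hat f(S)^2\log(1/\hat f(S)^2)\le Cd\ell=o(d\log d)$.

Polynomial constants give only $O(d\log d)$ in (d). I do not prove that the constants are bounded. For nonhomogeneous functions at the exact exponent $p_d$, the bound in (c) is subpolynomial only when $\log n=d^{o(1)}$.

**The idea.** In entropy terms, the inequality says that a spectral sample with entropy $u$ per element has weight at most about $e^{-u}$. The usual argument fixes variables so as to halve the degree. Each halving loses a constant amount of entropy per element, which produces a power of $d$. We divide the degree by $(\log d)^{1/3}$ in one step and lose $O(\sqrt{\log\log d})$ instead of $O(\log\log d)$.

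The loss is the information that the fixed values carry about the rest of the sample, and this is controlled by the energy of a drift. We arrange for the drift to be small in almost every coordinate. A small drift can be multiplied by a large complex number while the function stays controlled. The two-constants theorem then forces its energy to be small.

The restriction scheme goes back to Blei and [2]; compare also [8]. I borrow the drift representation of entropy (Föllmer, Lehec), conditioning on a subsample to reduce correlations (Montanari, Raghavendra–Tan), sampling of cut norms (Rudelson–Vershynin), and analytic continuation in the noise parameter (Pisier).

## 2. Notation and standard facts

We assume that $d$ is large; bounded $d$ is covered by the classical inequalities. Functions on the cube may be complex valued and are identified with their multilinear extensions. We write $\partial_j,\partial_U$ for derivatives, $g^{=s}$ for the homogeneous part of degree $s$, and $|v|_q$ for the $\ell_q$ norm of a vector. A *$t$-random subset* keeps each element independently with probability $t$.

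Let $\mathrm{kl}(q,p)$ be the relative entropy of Bernoulli laws. Put $\kappa(b)=\mathrm{kl}(\frac{1+b}2,\frac12)\in[b^2/2,b^2]$. A random point $X$ of the cube has *drift* $b_j=\mathbb E[X_j\mid X_{<j}]$. Its relative entropy with respect to the uniform law is
$$\mathcal E(X)=\mathbb E\sum_j\kappa(b_j).$$
The averaged conditional version $\mathcal E(X\mid\mathcal G)$ bounds the mutual information $I(\mathcal G;X)$.

**(F1)** Hypercontractivity: if $\deg h\le r$, then $\|h\|_q\le q^{r/2}\|h\|_2$ for $q\ge2$, and $\|h\|_2\le e^r\|h\|_1$.

**(F2)** Gibbs' inequality: $\mathbb E_\mu\log Y\le D(\mu\|\nu)+\log\mathbb E_\nu Y$.

**(F3)** If $\deg g\le d$ and $|g|\le1$ on the cube, then $|g(x+v)|\le\exp(Cd|v|_\infty^{1/2})$ for $x\in[-1,1]^n$ and $v\in\mathbb C^n$. To see this, write $x_j+v_j=\cos\zeta_j$ with $|\operatorname{Im}\zeta_j|\le C|v|_\infty^{1/2}$, and apply Phragmén–Lindelöf to $s\mapsto g(\cos(\operatorname{Re}\zeta+s\operatorname{Im}\zeta))$. Cauchy's estimate then gives $|\sum_j v_j\partial_jg|\le Cd^2|v|_\infty$.

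**(F4)** If $\deg g\le d$, then $\|g^{=s}\|_2\le(ed)^s\|g\|_1$. Indeed, V. Markov's coefficient bound applied to $\rho\mapsto g(\rho\,\cdot)\in L^1$ gives $\|g^{=s}\|_1\le d^s\|g\|_1$, and (F1) applies.

**(F5)** The two-constants theorem: let $V$ be subharmonic, with $V\le B$ on $|z|\le R$.

- If $V\le a$ on $[3/4,1]$ and $R\ge C$, then $V(0)\le a+C(B-V(0))/\log R$.
- If $V\le0$ on $[-R,-\tau]$ and $B\ge0$, then $V(0)\le B\min\{1,C\sqrt{\tau/R}\}$.

**(F6)** Let $q$ be a univariate polynomial of degree at most $d\le a$, with $|q(s)|\le e^{a|s|}$ on $[-1,1]$. Then
$$|q(z)|\le\exp\big(Ca|z|\log(e/|z|)\big)\quad(|z|\le1),\qquad |q'(0)|\le Ca\log a.$$
Indeed, Chebyshev's bound gives $\log|q(s)|\le Ca\log(1+|s|)$ on $\mathbb R$. Integrate this against the Poisson kernel.

## 3. Three analytic lemmas

Given $0<\eta\le1/10$, call step $j$ *soft* if $|b_j|\le\eta/2$, and *hard* otherwise. This splits $\mathcal E(X)=\mathcal E_s+\mathcal E_h$.

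**Lemma 1.** There is a real vector $v=v(X)$, with $|v|_\infty\le\eta$ and $\mathbb E|v|_2^2\le8\mathcal E_s$, that has the following property. Suppose $g(X)\ne0$ almost surely, $R\ge C$, and $B\ge\max_{|z|\le R}\mathbb E\log|g(X-zv)|$. Then
$$\mathbb E\log|g(X)|\le\log\|g\|_1+\mathcal E_h+\tfrac14\mathcal E_s+C\,\frac{B-\mathbb E\log|g(X)|}{\log R}.$$

*Proof.* Put $v_j=(b_j+|b_j|X_j)/(1+|b_j|)$ at soft steps and $v_j=0$ at hard steps. Fix $z\in[3/4,1]$. Give $X$ a second law, with drift
$$b_j'=\frac{zb_j}{1+(1-z)|b_j|}$$
at soft steps and drift $0$ at hard steps.

Under the second law, the variables $X_j-zv_j$ are martingale differences in $[-1,1]$. Rounding them independently to signs with these means produces a uniform point of the cube. By multilinearity, $\mathbb E'|g(X-zv)|\le\|g\|_1$.

A soft step contributes at most $(b_j-b_j')^2/(1-b_j'^2)\le\kappa(b_j)/4$ to the relative entropy of the first law with respect to the second. By (F2), the subharmonic function $\mathbb E\log|g(X-zv)|$ is at most $\log\|g\|_1+\mathcal E_h+\mathcal E_s/4$ on $[3/4,1]$. Apply (F5). ∎

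A random restriction need not lower the degree. The next lemma replaces degree reduction.

**Lemma 2.** Let $\deg f\le d$ and $|f|\le1$. Let $A$ be a $t$-random subset of $[n]$, with $k=td\ge1$, and let $x$ be an independent uniform point. Let
$$\eta=e^{-\alpha},\qquad\alpha\ge(\log d)^{2/3},\qquad\log R=\tfrac1{20}\min\{\alpha,\alpha^2/\log d\}.$$
There is $M(A,x)\ge1$ with $\mathbb EM\le Cde^{Ck}$ such that
$$|f(x+zv)|\le M(A,x)\,e^{|v|_2^2/2}$$
whenever $|z|\le R$ and $v$ is real, supported on $A$, and satisfies $|v|_\infty\le\eta$.

*Proof. Step 1: growth at a typical point.* Let $\deg g\le d$ and $|g|\le1$. We find $M_g(x)$ with $\mathbb EM_g\le Cd$ such that
$$|g(x+zW)|\le M_g(x)\exp\big(Cd\sqrt\Lambda\,|z|\log(e/|z|)\big)\qquad(|z|\le1)\tag{1}$$
for all $\Lambda\ge1$ and all real $W$ with $|W|_\infty\le1$ and $2|W|_2\le\Lambda\sqrt d$. Take
$$M_g=1+\sum_{m\le d}\sum_{s\ge0}2^{-s}\Big(\frac{s!}{d^s}\sum_{|U|=s}|\partial_Ug^{=m}(x)|^2\Big)^{1/2}.$$
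Parseval gives $\mathbb EM_g\le Cd$. Taylor's formula and Cauchy–Schwarz give, for complex $\rho$ and $z$,
$$|g(\rho x+zW)|\le M_g\max\{1,|\rho|\}^de^{d\Lambda|z|}.$$

Let $\tau$ be real with $\Lambda|\tau|\le1$. On the disc $|\rho-1|\le\Lambda|\tau|$, the function $\log|g(\rho x+\tau W)|$ is at most $\log M_g+2d\Lambda|\tau|$. It is nonpositive for $0\le\rho\le1-|\tau|$. Hence (F5) gives
$$|g(x+\tau W)|\le M_ge^{Cd\sqrt\Lambda|\tau|}.$$
For $\Lambda|\tau|\ge1$ the same bound follows from (F3). Now (F6) proves (1).

*Step 2: sampling.* Let $\xi=1_A$, and let $\epsilon$ be a vector of independent signs. Put
$$\mathcal B=\{v:|v|_\infty\le\eta,\ |v|_2\le1\},\qquad\mathcal B'=\{v:|v|_\infty\le t\eta,\ |v|_2^2\le t\}.$$
For bounded $\mathcal T\subset\mathbb R^n$, let $\sigma=\sup_{a\in\mathcal T,v\in\mathcal B'}\langle a,v\rangle$. We claim that
$$\mathbb E\sup_{a\in\mathcal T,v\in\mathcal B}\langle a,\xi v\rangle\le2\sigma+2\eta\,\mathbb E\sup_{a\in\mathcal T}\langle a,\epsilon\xi\rangle.\tag{2}$$
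The function $h(s)=\max_{|y|\le\eta}(sy-\sigma y^2)$ is $\eta$-Lipschitz, and $\langle a,\xi v\rangle\le\sigma+\sum\xi_jh(a_j)$ for $v\in\mathcal B$. Also
$$t\sum_jh(a_j)=\max_{|v|_\infty\le\eta}\big(\langle a,tv\rangle-\sigma t|v|_2^2\big)\le\sigma,$$
because $\langle a,tv\rangle\le\sigma\max\{1,\sqrt t|v|_2\}$. Symmetrization and the contraction principle, applied to $\sum(\xi_j-t)h(a_j)$, give (2).

*Step 3: Taylor coefficients.* Colour the coordinates independently and uniformly with $r$ colours. Let $N_r$ be the supremum of $|D^rf(x)[\xi v^1,\dots,\xi v^r]|$ over vectors $v^a\in\mathcal B$ supported on colour $a$.

For $v$ as in the lemma, evaluate $D^rf(x)$ on the $r$ coloured parts of $v$. The average over colourings is $r^{-r}D^rf(x)[v,\dots,v]$. Since $\max\{1,s\}\le e^{s^2/2}$, it follows that
$$|D^rf(x)[v,\dots,v]|/r!\le e^re^{|v|_2^2/2}\,\mathbb E_{\rm col}N_r.$$
So we may take $M=1+\sum_{r\ge1}(eR)^r\mathbb E_{\rm col}N_r$.

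Applying (2) to one colour at a time, with real parts of unimodular multiples, gives
$$\mathbb EN_r\le2^r\sum_{J\subset[r]}\eta^{|J|}\,\mathbb EY_J.$$
Here $Y_J=\sup|D^rf(x)[y^1,\dots,y^r]|$, where $y^a$ is supported on colour $a$. It equals $\epsilon\xi$ there if $a\in J$, and ranges over $\mathcal B'$ otherwise. We bound $Y_J$ in two ways. Put $b=|J|$.

First, Cauchy–Schwarz and Parseval give
$$\mathbb EY_J^2\le t^r\,\frac{r!}{r^r}\binom dr\le(k/r)^r\le e^k.$$

Second, let $g$ be the derivative of $f$ in the $b$ directions $y^a$, $a\in J$. By (F3), $|g|\le(Cd^2)^b$. After normalizing $g$, apply (1) with
$$W=(t\eta)^{-1}\sum_{a\notin J}\pm y^a,\qquad\Lambda=2(1+r/k)/\eta,\qquad|z|=t\eta^{2/3}.$$
The exponent in (1) is at most $C(k+r)$, since $\eta^{1/6}(\log d+\alpha)\le1$. Cauchy's estimate for the coefficient of $z^{r-b}$, followed by polarization over the signs, yields
$$\mathbb EY_J\le Cd\,e^{C(k+r)}d^{2b}\eta^{(r-b)/3}.$$

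Use the second bound if $b\le r\alpha/(12\log d)$, and the first otherwise. This gives $\mathbb EN_r\le Cd\,e^{C(k+r)}R^{-5r/3}$. Since $R$ is large, summing over $r$ finishes the proof. ∎

**Lemma 3.** Let $\deg g\le d$, $|g|\le1$, $\deg h\le r$ and $\|h\|_2=1$. Suppose that $\|\partial_jh\|_2^2\le e^{-\alpha}$ for all $j$, where $\alpha\ge C(r+\log d)$. If $\mathbb E|gh|\ge e^{-200\alpha}$, then $\mathbb E|gh|\le C\|g\|_1$.

*Proof.* Let $\Omega$ be the event that $\mathbb E[|\partial_jh|^2\mid x_{<j}]\le e^{-\alpha/2}$ for all $j$. Taking 2000th moments, and using (F1) and $\sum_j\|\partial_jh\|_2^2\le r$, gives $\mathbb P(\Omega^c)\le e^{-900\alpha}$. Thus $Z=\mathbb E|gh|1_\Omega\ge\frac12\mathbb E|gh|$.

Let $X$ have density $|gh|1_\Omega/Z$. Then
$$\log Z=\mathbb E\log|g(X)|+\mathbb E\log|h(X)|-\mathcal E(X).\tag{3}$$
By (F2), $\mathbb E\log|h(X)|\le\mathcal E(X)/2$. So (3) shows that both $\mathcal E(X)$ and $-\mathbb E\log|g(X)|$ are at most $C\alpha$.

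Apply Lemma 1 with $\eta=e^{-\alpha/8}$ and $R=e^{\alpha/16}$. By (F3) we may take $B=C$. This gives
$$\mathbb E\log|g(X)|\le\log\|g\|_1+\mathcal E_h+\mathcal E_s/4+C.$$

Under the uniform law, the martingale $V_j=1+\mathbb E[|h|^2\mid x_{\le j}]$ satisfies $V_j=V_{j-1}(1+\sigma_jx_j)$. Here $\sigma_j$ is predictable, and $|\sigma_j|\le2e^{-\alpha/4}$ on $\Omega$. The conditional mean of $\log(1+\sigma_jX_j)$ is always at most $\kappa(b_j)$. At a hard step it is at most $|\sigma_jb_j|\le8e^{-\alpha/8}\kappa(b_j)$. Therefore $2\mathbb E\log|h(X)|\le\mathcal E_s+C$. Insert both estimates in (3). ∎

## 4. The main proposition

Let $f=f_\omega$ depend on a random parameter $\omega$, with $\deg f\le d$ and $|f|\le1$. Fix $t_0\in\{1,\frac12\}$, and put
$$\theta=(\log d)^{-1/3},\qquad k_i=\theta^it_0d.$$

For each $i\ge0$ with $k_i\ge1$, take a $\theta^i$-random set $A$ and fix the other coordinates uniformly. Call the restricted function $f_F$. Let $a_j=\|\partial_jf_F\|_1$ for $j\in A$, with decreasing rearrangement $(a_m^*)$. Define
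$$\pi_i(s)=\frac{e^s}{k_i}\,\mathbb E\sum_{m>k_ie^s}(a_m^*)^2,\qquad\beta(u)=e^{-u}+\sum_i\sum_{s\in\mathbb Z}e^{-|s-u|/10}\pi_i(s).$$

**Proposition 4.** Let $u\ge0$ be an integer and let $w>0$. Suppose a law $Q$ of $(\omega,S)$ has these properties.

1. Its density with respect to (law of $\omega$) $\times$ (counting measure) is at most $|\hat f_\omega(S)|^2/w$.
2. $S$ is distributed as a $t_0$-random subset of a random set $S_*$ with $|S_*|\le d$.
3. $H(S\mid\omega)\ge uk_0$.

Then $we^u\le e^{C\ell}\beta(u)$.

Parseval gives $w\le1$. The claim is trivial if $w<e^{-2u}$, or if $u<C_0\ell$ for a fixed $C_0$. So assume
$$L_0:=\log(1/w)\le2u,\qquad u\ge C_0\ell.$$
The constant $C_0\ge1$ is chosen in Section 6, and the constants before that point do not depend on it. Put
$$\lambda=u/10,\qquad\eta=e^{-\lambda/5},$$
and take $R$ from Lemma 2. Then
$$\theta^2\lambda\ge1,\qquad\theta\log R\ge1,\qquad u/\log R\le C\sqrt{\log\log d}.\tag{4}$$

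### States

At each stage there are two disjoint sets $A,B$ of live coordinates. Initially $A=[n]$ and $B=\emptyset$. The next sets $A',B'$ are disjoint $\theta$-random subsets of $A$, chosen independently of the past.

The variable $F$ records $\omega$, the sets chosen so far, and the values of the coordinates that are no longer live. Under the *reference law*, $\omega$ has its original law and these values are independent and uniform.

We construct another law, still called $Q$, under which $S$ is the live part of the original sample. At stage $i$ we therefore have $\mathbb E|S\cap A|\le k_i$ and $\mathbb E|S\cap B|\le k_i$. The density of $(F,S)$ with respect to the reference law and counting measure is always written as
$$e^L|\hat f_F(S)|^2,$$
and we maintain $L\le L_0$. In the rest of the proof, expectations and entropies refer to $Q$.

**Lemma 5.** Let $V$ be a set of live coordinates determined by $F$, and let $T=S\setminus V$. We can assign values $X$ to $V$, in any order determined by $(F,T)$, so that $L\le L_0$ persists and $\mathbb EL$ decreases by some $\Delta\ge0$. Moreover,
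$$\mathcal E(X\mid F,S)=\mathcal E(X\mid F,T)+I(S;X\mid F,T)\le8\mathbb E|S|+8\Delta.$$
If $b_j=\mathbb E[X_j\mid F,T,X_{<j}]$ and $q_j=Q(j\in S\mid F,T,X_{<j})$, then
$$b_j^2\le8q_j+8\varepsilon_j,\qquad\varepsilon_j\ge0,\qquad\mathbb E\sum_j\varepsilon_j=\Delta.\tag{5}$$
The rule for $X_j$ uses only the currently restricted function and the currently live part of $S$.

*Proof.* Let $S'$ be that live part. Let $a$ and $b$ be the current Fourier coefficients at $S'\setminus\{j\}$ and $S'\cup\{j\}$. Set $X_j=\pm1$ with probability
$$\frac{|a\pm b|^2}{2(|a|^2+|b|^2)}.$$
Put $p=|b|^2/(|a|^2+|b|^2)$ and $q=Q(j\in S\mid F,X_{<j},S'\setminus\{j\})$.

The new coefficient is $a+bX_j$. Hence the new value of $e^L$ is the average of its two old values, with weights $1-p$ and $p$. This preserves $L\le L_0$ and lowers $\mathbb EL$ by $\mathbb E\,\mathrm{kl}(q,p)$.

The squared bias of $X_j$ is at most $4p\le8q+8\,\mathrm{kl}(q,p)$, since $(\sqrt p-\sqrt q)^2\le\mathrm{kl}(q,p)$. Summing over $j$ gives the entropy bound. Conditional Jensen gives (5). ∎

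### Truncated entropy

Let $\mathsf h$ be the binary entropy function, and define
$$\psi(q)=\begin{cases}q\log(e^{-\lambda}/q)+q,&q\le e^{-\lambda},\\ e^{-\lambda},&q\ge e^{-\lambda}.\end{cases}$$
Both $\psi$ and $\mathsf h-\psi$ are concave. Thus extra conditioning lowers $\mathbb E\psi(Q(j\in S\mid\cdot))$, and lowers it by at most the corresponding conditional mutual information. Also, for every $p>0$,
$$\mathsf h(q)\le\psi(q)+(\lambda+1)q,\qquad\psi(q)\le q\log^+(e^{-\lambda}/p)+p.\tag{6}$$

Give the elements of $A$ independent uniform times $\tau_j\in[0,1]$. Define
$$e(s)=\mathbb E\sum_{j\in A}\mathsf h\big(Q(j\in S\mid F,\tau,S\cap\{l\in A\setminus\{j\}:\tau_l<s\})\big).$$
Define $\tilde e(s)$ in the same way with $\psi$ in place of $\mathsf h$. The functions $e$, $\tilde e$ and $e-\tilde e$ are nonincreasing. Put
$$H=\int_0^1e=H(S\cap A\mid F),\qquad\Phi=\int_0^1\tilde e,\qquad\delta=\frac1\theta\int_0^\theta e-H\ge0.$$
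The first identity is the chain rule.

## 5. One step

**Lemma 6.** Let $k=k_i\ge1$. We can pass to the next stage, lowering $\mathbb EL$ by some $\Delta\ge0$, so that
$$H'/\theta\ge H+\delta-C(k+\Delta)/\theta,\tag{7}$$
$$\Phi'/\theta\ge\Phi-4\theta\delta-C(k+\Delta)-W/\theta,\tag{8}$$
where
$$W\le C\Big(1+\Delta+\frac{k+\delta}\lambda+\frac{k+u+\log d+\theta(H+\delta)}{\log R}\Big).\tag{9}$$

*Proof.* **Construction.** Put
$$B'=\{\tau<\theta\},\quad A'=\{\theta\le\tau<2\theta\},\quad T_0=S\cap B',\quad T=S\cap(A'\cup B').$$
For $j\in A\setminus B'$, let $p_j=Q(j\in S\mid F,B',T_0)$. Split $A\setminus B'$ into
$$P=\{j:p_j>e^{-\lambda}\},\qquad N=\{j:p_j\le e^{-\lambda}\}.$$
Note that $\mathbb E|P|\le ke^\lambda$.

Use Lemma 5 to assign values $X$ to $B\cup(P\setminus A')$ and then values $Y$ to $N\setminus A'$, each in increasing order of index.

We sometimes replace $Y$. Condition on $\mathcal G=(F,A',B',T,X)$, and let $\varrho$ be the density of this tuple. Put $g(y)=\hat f_{F,X,y}(T)$. If $Y$ has conditional density $m$, the new value of $L$ is
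$$L'=\log\big(\varrho\,m(Y)/|g(Y)|^2\big).$$
Let $\bar L$ be its conditional mean.

If $\log(4\varrho/\|g\|_1^2)\le\bar L$, resample $Y$ with the density $m^*$ proportional to $|g|1_{\{|g|\ge\|g\|_1/2\}}$. The normalizing constant is at least $\|g\|_1/2$. So after resampling,
$$L'\le\bar L\le L_0\qquad\text{and}\qquad L'\le\bar L-\log m^*(Y).$$
In particular, the relative entropy of the new $Y$ is at most the additional decrease in the mean of $L$.

Let $\Delta$ be the total decrease of $\mathbb EL$, and let $W=\mathcal E(Y\mid\mathcal G)$ for the final $Y$. Lemma 5 gives
$$\mathcal E(X\mid F,A',B',S)+W\le C(k+\Delta).\tag{10}$$

**Proof of (7).** Before any values are assigned, $S\cap A'$ has conditional entropy $\int_0^\theta e=\theta(H+\delta)$. By (10), the values reveal at most $C(k+\Delta)$ about it.

**Proof of (9).** The resampled cases contribute at most $\Delta$ to $W$. In this part of the proof, $Y$ denotes the original variable from Lemma 5.

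For a value of $\mathcal G$ that is not resampled, we have, conditionally,
$$\mathcal E(Y)-\log4<2\mathbb E\log|g(Y)|-2\log\|g\|_1.$$
Combine this with Lemma 1, writing $B_*$ for the maximum appearing there. We obtain
$$\mathcal E(Y)\le3\mathcal E_h+C+C\,\frac{B_*-\mathbb E\log|g(Y)|}{\log R}.\tag{11}$$
The right side is always nonnegative, so it suffices to bound its mean over all $\mathcal G$.

Given $(F,B',T_0)$, consider the indicators $1_{j\in S}$ for $j\in A\setminus B'$. On average, the sum of their entropies exceeds their joint entropy by
$$(1-\theta)e(\theta)-\int_\theta^1e\le\delta.$$
Let $q_j$ be as in (5). Subadditivity of entropy and Lemma 5 now give
$$\mathbb E\sum_{j\in N\setminus A'}\mathrm{kl}(q_j,p_j)\le\delta+I(S;X,Y\mid F,A',B',T)\le\delta+C(k+\Delta).$$
If $q_j>e^{-\lambda/2}$, then $\mathrm{kl}(q_j,p_j)\ge\lambda q_j/4$, because $p_j\le e^{-\lambda}$. If $q_j\le e^{-\lambda/2}$ and the step is hard, then (5) gives $b_j^2\le16\varepsilon_j$. Hence
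$$\mathbb E\,\mathcal E_h\le C(\delta+k)/\lambda+C\Delta.$$

Next, $g$ is an average of $\pm f$ over the coordinates in $A'\cup B'$. Let $\bar M$ be the corresponding average of $M$ from Lemma 2. Then $B_*\le4\mathcal E(Y)+\mathbb E[\log\bar M\mid\mathcal G]$. By Parseval, the density of the new restriction $F'$ is at most $e^{L_0}$. Thus (F2) gives
$$\mathbb EB_*\le C(k+\Delta+u+\log d).$$
Finally,
$$-2\mathbb E\log|g(Y)|=\mathbb EL'-\mathbb E\log(\varrho m)\le L_0+H(T\mid F')\le2u+2\theta(H+\delta).$$
These three estimates and (11) prove (9).

**Proof of (8).** Given $A'$ and $B'$, the times are independent of $(F,S,X,Y)$. So we may compute $\Phi'$ using the order $\tau$. Let
$$\mathcal Y=(F,\ B',\ T_0,\ \tau|_P,\ S\cap A'\cap P,\ X).$$
For an interval $J\subset[\theta,1]$, put
$$\Sigma(J)=\mathbb E\sum_{j\in N,\ \tau_j\in J}\psi\big(Q(j\in S\mid\mathcal Y,\tau,S\cap N\cap\{\tau<\tau_j\})\big).$$

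In the definition of $\Phi'$, condition further on $\mathcal Y$ and discard the terms $j\in P$. Then remove $Y$ from the conditioning, which costs at most $W$ by the chain rule. This gives
$$\Phi'\ge\Sigma([\theta,2\theta])-W.$$

The rule producing $X$ does not use the times on $N$. Conditionally on $(\mathcal Y,S)$, those times are therefore still independent and uniform on $[\theta,1]$. It follows that $\Sigma$ has a nonincreasing density, and
$$\Sigma([\theta,2\theta])\ge\frac\theta{1-2\theta}\,\Sigma([2\theta,1]).$$

In $\Sigma([2\theta,1])$, condition each term further on all of $S\cap A\cap\{\tau<\tau_j\}$. This set already determines $T_0$ and $S\cap A'\cap P$. Restoring the terms $j\in P$ costs at most $e^{-\lambda}\mathbb E|P|\le k$. Removing $X$ costs at most $C(k+\Delta)$, by (10). Therefore
$$\Sigma([2\theta,1])\ge\int_{2\theta}^1\tilde e-C(k+\Delta).$$

Since $e-\tilde e$ and $e$ are nonincreasing, $\frac1{2\theta}\int_0^{2\theta}\tilde e-\Phi\le\delta$. So $\int_{2\theta}^1\tilde e\ge(1-2\theta)\Phi-2\theta\delta$, and (8) follows. ∎

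## 6. Proof of Proposition 4

### Iteration

Let $I$ be the last index with $k_I\ge(\log u)^2$, or $0$ if there is none. Put $k=k_I$. Then
$$I\le\frac{3\log d}{\log\log d},\qquad\min\{(\log u)^2,d/2\}\le k\le(\log u)^2/\theta.$$

Apply Lemma 6 $I$ times. Write $m_i,\varphi_i,\nu_i$ for the values of $H,\Phi,\delta$ at stage $i$, divided by $k_i$. We have $m_0\ge u$, and $m_i\le\varphi_i+\lambda+1$ by (6). Using (4) and $\log d\le uk_{i+1}$, Lemma 6 becomes
$$m_{i+1}\ge m_i+\nu_i-C/\theta-C\Delta_i/k,$$
$$\varphi_{i+1}\ge\Big(1-\frac C{\log R}\Big)\varphi_i-C\Big(1+\theta\nu_i+\frac u{\log R}+\frac{\Delta_i}k\Big).$$

Let $\zeta=\varphi_I-(u-\lambda-1)$ and $\Delta=\sum\Delta_i$. The first inequality gives
$$\sum\nu_i\le\zeta+CI/\theta+C\Delta/k.$$
Iterating the second and substituting this bound gives
$$(1+C\theta)\zeta\ge-C\big(I+Iu/\log R+\Delta/k\big)\ge-C\ell-C\Delta/k.$$

Finally, assign values to the last set $B$ by Lemma 5, and include the resulting decrease in $\Delta$. This lowers $\Phi$ by at most $C(k+\Delta)$. Now $S\subset A$, and
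$$\Phi\ge k(u-\lambda-C\ell)-C_1\Delta.\tag{12}$$
The set $S$ is distributed as a $(k/d)$-random subset of $S_*$. Write $\mathbb E|S|=\gamma k$, with $\gamma\le1$.

Put $\sigma=\min\{L_0-L,L_0\}\in[0,2u]$. Parseval gives $Q(L\le-y)\le e^{-y}$, so $\Delta\le\mathbb E\sigma+1$. If $I\ge1$, Markov's and Chernoff's inequalities give $Q(|S|\le4C_1)\le2(1-\gamma)+1/u$. If $I=0$, then $\Delta=0$. In both cases,
$$C_1\Delta\le\tfrac14\mathbb E[|S|\sigma]+Cu(1-\gamma)+C.\tag{13}$$

### An upper bound for $\Phi$

Rank the elements $j\in A$ by decreasing $a_j=\|\partial_jf_F\|_1$. Put
$$y_j=\log(\operatorname{rank}(j)/k)-u,\qquad\chi(y)=y+|y|/2,\qquad z_j=\chi(y_j)+\sigma/4.$$
Then $\sum_je^{-u-\chi(y_j)}\le Ck$.

Let $r=20k$. For distinct $j,l$, write $j\to l$ if
$$Q(j,l\in S,\ |S|\le r\mid F)>e^{-\lambda/2}\,Q(j\in S\mid F).$$
Each $j$ points to at most $re^{\lambda/2}$ coordinates. Call $l$ *predicted* if $j\to l$ for some $j\in S$ with $\tau_j<\tau_l$. Call $S$ *bad* if $|S|\le r$ and it contains a pair $j\to l$. A bad set has a predicted element with probability at least $1/2$ over the times.

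Use the second inequality of (6), with $p=e^{-\lambda}$ for predicted coordinates and $p=e^{-u-\chi(y_j)}$ for the others. This gives
$$\Phi\le Ck+\mathbb E\sum_{j\in S\text{ not predicted}}(u-\lambda+\chi(y_j))_+.$$
Combine this with (12) and (13). For $\ell_1=C\ell$ with a suitable constant,
$$k(u-\lambda-\ell_1+1)-Cu(1-\gamma)\le\mathbb E\sum_{j\in S}\Big[1_{j\text{ not predicted}}\,(u-\lambda+\chi(y_j))_++\frac\sigma4\Big].$$

Choose $C_0$ so that $\ell_1\le u/10$. Then $u-\lambda-\ell_1\ge0.8u$. Every summand is at most $u-\lambda-\ell_1+(z_j+\ell_1)_+$, and a predicted summand is at most $u/2$. Since $k$ is large, we conclude that
$$k+\frac u{10}\,Q(\text{bad})\le\mathbb E\sum_{j\in S}(z_j+\ell_1)_+.\tag{14}$$

### Comparison with the derivatives

Put $\Xi=\beta(u)/(we^u)$. We must show that $\Xi\ge e^{-C\ell}$.

Fix an event $\mathcal C$ determined by $(F,S)$. For given $F$, $j$ and an integer $b\ge0$, let
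$$p=Q(\mathcal C,\ j\in S,\ \sigma\ge b\mid F).$$
If $p>0$, define $h$ to have a coefficient of modulus $(Q(S\mid F)/p)^{1/2}$ at $S\setminus\{j\}$ for each set $S$ counted here. Give that coefficient the phase of $\hat f_F(S)$. Then $\|h\|_2=1$. If $\rho(F)$ denotes the density of $F$, the bound $L\le L_0-b$ gives
$$\langle\partial_jf_F,h\rangle^2\ge we^b\rho(F)\,p.\tag{15}$$

Suppose that $\langle\partial_jf_F,h\rangle^2\le\Theta a_j^2$ for all triples $(F,j,b)$ under consideration. Sum (15) over $j$ and integrate over the reference law. For each integer $y$, the expected number of these $j\in S$ with $y_j>y$, on $\mathcal C\cap\{\sigma\ge b\}$, is at most
$$k\,\Theta\,\Xi\,e^{-b-y+|y|/10}.$$
With $z=\chi(y)+b/4$, a check of the two signs of $y$ shows that
$$b+y-|y|/10\ge\min\{z/2,3z\}+(b+|y|)/10.$$
Now sum over the unit cells in $(y_j,\sigma)$. For the elements under consideration, and for every $v\ge0$,
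$$\mathbb E\,1_{\mathcal C}\sum(z_j+\ell_1)_+\le Ce^{4\ell_1}k\Theta\Xi,\qquad\mathbb E\,1_{\mathcal C}\sum(z_j-v)_+\le Ce^{-v/2}k\Theta\Xi.\tag{16}$$

We use (16) to bound the right side of (14) in three parts.

*Exceptional sets.* For $\mathcal C=\{|S|=s\}$, (F4) allows $\Theta=(ed)^{2s}$. Take $v=Cs\log d$ in (16) and sum over $s$. Any event $\mathcal A$ then contributes at most
$$C\log d\cdot\mathbb E[1_{\mathcal A}|S|^2]+Ck\Xi.$$
For $\mathcal A=\{|S|>r\}$, the first term is at most $1$. This follows from Chernoff's inequality if $k\ge(\log u)^2$; otherwise $|S|\le d\le2k$.

If $u>(\log d)^3$, then $Cr^2\log d\le u/10$, so bad sets contribute at most $\frac u{10}Q(\text{bad})+Ck\Xi$. In this case it remains to treat $\mathcal C=\{|S|\le r,\ S\text{ not bad}\}$. If $u\le(\log d)^3$, we treat all of $\mathcal C=\{|S|\le r\}$.

*Large ranks and negligible triples.* Put $u_*=\max\{u,(\log d)^3\}$. If $y_j>u_*$, then $z_j+\ell_1\le3(z_j-u_*/2)$. Since $r\log d=o(u_*)$, (F4) and (16) show that these elements contribute at most $Ck\Xi$.

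There are at most $ke^{2u_*}$ remaining ranks, and each element of such a rank contributes at most $3u_*$. Discard the triples with
$$we^b\rho(F)\,p<e^{-10u_*}.$$
For each $b$, their total $Q$-mass is at most $ke^{-6u_*}$. When $u>(\log d)^3$, also discard the triples with $p<e^{-\lambda/4}Q(j\in S\mid F)$. For each $b$, these have mass at most $ke^{-\lambda/4}$. Since $b\le2u$, all discarded triples together contribute at most $k/4$.

*The remaining triples.* By (15), these satisfy $\langle\partial_jf_F,h\rangle\ge e^{-5u_*}$.

If $u>(\log d)^3$, no set used in $h$ contains an $l$ with $j\to l$. Hence $\|\partial_lh\|_2^2\le e^{-\lambda/4}$ for all $l$. Lemma 3, with $\alpha=u/40$, allows $\Theta=C$.

If $u\le(\log d)^3$, Hölder's inequality and (F1) give
$$\langle\partial_jf_F,h\rangle\le u_*^{r/2}a_j^{1-1/u_*}.$$
This forces $a_j\ge e^{-20u_*}$, and therefore allows $\Theta=Cu_*^r\le e^{C\ell}$.

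In both cases (14) and (16) give $k\le k/2+e^{C\ell}k\Xi$. This proves Proposition 4. ∎

## 7. Proofs of the theorems

### Two bounds for $\beta$

Put $\Gamma=d^{-1}\big\|\sum_j|\partial_jf|\big\|_2$, where the norm is taken over $\omega$ and $x$. Since $ma_m^*\le\sum_j a_j$, Jensen's inequality gives
$$\sum_s\pi_i(s)\le\frac2{k_i^2}\,\mathbb E\Big(\sum_{j\in A}|\partial_jf(x)|\Big)^2\le\frac2{k_i^2}\big(\theta^{2i}d^2\Gamma^2+\theta^id\big).$$
Therefore
$$\sum_{u\ge0}\beta(u)\le C(1+\Gamma^2)\log d.\tag{17}$$

Now let $f$ be real. Let $\mathcal N$ be the operator that multiplies $x^S$ by $|S|$, and let $M_f$ be multiplication by $f$. Then $e^{is\mathcal N}M_fe^{-is\mathcal N}$ is a trigonometric polynomial in $s$ of degree at most $d$ and norm at most $1$. Bernstein's inequality gives $\|[\mathcal N,M_f]\|\le d$; compare [9].

Apply this commutator to $e^{i\xi f}$. With $\delta_j=2x_j\partial_jf$, we obtain
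$$\Big\|\sum_j\delta_je^{-i\xi\delta_j}\Big\|_2\le2d\qquad(\xi\in\mathbb R).$$
Integrate against the Fourier transform of a dilate of a fixed smooth odd bump that is nonnegative on $(0,\infty)$. For every $m$, this gives
$$\Big\|\sum_j|\partial_jf|\,1_{\{e^{-m-1}<|\partial_jf|\le e^{-m}\}}\Big\|_2\le Cd.\tag{18}$$

For $s\ge0$, split $a_j=a_j'+a_j''$ according to whether $|\partial_jf|>e^{-s}$ or not. By (18),
$$\mathbb E\Big(\sum a_j'\Big)^2\le Ck_i^2(1+s)^2,\qquad\mathbb E\sum(a_j'')^2\le Ck_ie^{-s}.$$
Also $\sum_{m>N}(a_m^*)^2\le2(\sum a_j')^2/N+2\sum(a_j'')^2$ for every $N>0$. Hence $\pi_i(s)\le C(1+s)^2$. For $s<0$, Parseval gives $\pi_i(s)\le2$. Thus
$$\beta(u)\le C(1+u)^2\log d.\tag{19}$$

### The cube and multilinear forms

Let $c_1\ge c_2\ge\cdots$ be the moduli of the coefficients. Put
$$Z_u=e^u\sum_{m\ge e^{ud}}c_m^2,\qquad m_0=\lceil e^{ud}\rceil.$$
If $Z_u>0$, define $Q(S)=\min\{|\hat f(S)|^2,c_{m_0}^2\}/w$, where $w$ is the normalizing constant. Every probability is at most $1/m_0$, so $H(S)\ge ud$. Also $we^u\ge Z_u$. Proposition 4 with $t_0=1$ gives
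$$Z_u\le e^{C\ell}\beta(u).\tag{20}$$

Together with (19), this proves Theorem 2(a). Part (d) follows from
$$\sum c_m^2\log(1/c_m^2)\le C+2\sum c_m^2\log m\le C+2d\sum_ue^{-u}Z_u$$
and the trivial bound $e^{-u}Z_u\le1$.

For $p=2d/(d+1-\varepsilon)$, Hölder's inequality on each block $e^{ud}\le m<e^{(u+1)d}$ gives
$$\sum c_m^p\le C\sum_u(e^{-\varepsilon u}Z_u)^{p/2}.\tag{21}$$
This proves (b).

For $\varepsilon=0$ we also use the known Lorentz inequality
$$\sum_m c_m\,m^{-(d-1)/(2d)}\le C^d.$$
It holds for polynomials of degree at most $d$ that are bounded by $1$ on the cube [1, §4.2] or on the polydisc [10, Theorem 16]. Since $(\sum_{m\ge N}c_m^2)^{1/2}\le C\sum_{m\ge N/2}c_m/\sqrt m$, it gives $\sum_uZ_u^{1/2}\le C^d$. By (21) and Hölder's inequality,
$$\sum c_m^{p_d}\le C\Big(\sum_uZ_u\Big)^{\frac{d-1}{d+1}}\Big(\sum_uZ_u^{1/2}\Big)^{\frac2{d+1}}\le C\Big(\sum_uZ_u\Big)^{\frac{d-1}{d+1}}.$$
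Now (17) and (20) yield
$$\|c\|_{p_d}\le e^{C\ell}(1+\Gamma).\tag{22}$$

Summing (18) over $0\le m\le\log n$ gives $\Gamma\le C\log(en)$. Alternatively, replace $f$ by $f(\rho\,\cdot)$ with $\rho=1-1/d$, which changes each coefficient by a factor of at most $4$. Bernstein's inequality for $f(\cos\vartheta_1,\dots,\cos\vartheta_n)$ gives
$$\sqrt{1-\rho^2}\,\sum_j|\partial_jf(\rho x)|\le d.$$
So the new function has $\Gamma\le\sqrt d$. This proves Theorem 2(c).

If $f$ is real and $d$-homogeneous, then $|f(x+sv)|\le(1+|s|)^d$ for real $s$ and $v\in[-1,1]^n$. By (F6), $\Gamma\le C\log d$. Hence $\mathrm{BH}^{=d}\le e^{C\ell}$.

A $d$-linear form restricts to a $d$-homogeneous function on a cube with the same coefficients. Taking real and imaginary parts gives the bounds for $B_d^{\mathbb R}$ and $B_d^{\mathbb C}$.

### The polydisc

Let $P=\sum c_\alpha z^\alpha$ satisfy $|P|\le1$ on $\mathbb T^n$. By adding a variable, we may assume that $P$ is $d$-homogeneous. For uniform $\omega=(z^+,z^-)\in\mathbb T^{2n}$, define
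$$f_\omega(x)=P(z_1^{\pm},\dots,z_n^{\pm}),$$
where the $j$th superscript is the sign of $x_j$. This function has degree at most $d$. Orthogonality gives
$$\mathbb E_\omega|\hat f_\omega(S)|^2=\sum_{\operatorname{supp}\alpha\supset S}2^{-|\operatorname{supp}\alpha|}|c_\alpha|^2.$$

Define $Z_u$, $w$ and a law on $\alpha$ from the coefficients of $P$, exactly as above. Let $S_*=\operatorname{supp}\alpha$, and let $S$ be a $\frac12$-random subset of $S_*$. Given $S$, choose $\omega$ with density proportional to $|\hat f_\omega(S)|^2$. Conditions 1 and 2 of Proposition 4 hold with $t_0=\frac12$.

At most $2^d$ monomials have a given support. Shearer's inequality therefore gives
$$H(S)\ge\tfrac12H(S_*)\ge\tfrac d2(u-\log2).$$
An analytic polynomial $G$ of degree at most $d$ satisfies $\|G\|_4^4\le4^d\|G\|_2^4$, because each monomial of $G^2$ has at most $4^d$ factorizations. Applied to $G(\omega)=\hat f_\omega(S)$, this and Jensen's inequality give $I(S;\omega)\le d\log4$. Hence $H(S\mid\omega)\ge(u-4)d/2$.

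It follows that $Z_u\le e^{C\ell}\beta(u-4)$ for $u\ge4$. So (22) holds for the coefficients of $P$, with $\Gamma$ computed from $f_\omega$. It remains to bound $\Gamma$.

Fix $z\in\mathbb T^n$, and let $z^{j,\vartheta}$ be $z$ with its $j$th coordinate rotated by $\vartheta$. For real functions $\epsilon_j$ with $|\epsilon_j|\le1$, define commuting convolution operators
$$K_jP(z)=\int\epsilon_j(\vartheta)\big(P(z^{j,\vartheta})-P(z)\big)\frac{d\vartheta}{2\pi}.$$
The polynomial $q(s)=\prod_j(1+sK_j)P(z)$ has degree at most $d$.

For real $0<|s|\le1/8$, the Poisson kernel of radius $\rho=1-4|s|$ is at least $2|s|$. Its convolution with the kernel of $1+sK_j$ is therefore a probability measure. By homogeneity $\rho^d|q(s)|\le1$, so $|q(s)|\le e^{8d|s|}$. Now (F6) gives $|q'(0)|\le Cd\log d$.

Choosing the $\epsilon_j$ to match the signs of real and imaginary parts, we obtain
$$\sum_j\int|P(z^{j,\vartheta})-P(z)|\,\frac{d\vartheta}{2\pi}\le Cd\log d.$$
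Given the point $z$ selected by $(\omega,x)$, the variables $|\partial_jf_\omega(x)|$ are independent and lie in $[0,1]$. By the last display, their means sum to at most $Cd\log d$. Hence $\Gamma\le C\log d$, and (22) gives $D_d\le e^{C\ell}$. This completes the proof of Theorem 1. ∎
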